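# The parity of partition and multipartition functions beyond the exponent 3/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Judge, Keith and Zanello showed that positive odd density of certain multipartition functions $p_t(n)$ would imply positive odd density of $p(n)$. We make this transfer quantitative and obtain unconditional results from it. For every $t\ge1$, the function $p_t(n)$ takes each parity for $\gg X^{11/14-\varepsilon}$ integers $n\le X$. The best previous exponent was $3/4$ for $p(n)$, and $1/2$ for the odd values of general $p_t(n)$. For arbitrarily large $X$, $p(n)$ is odd for more than $X^{0.809}$ integers $n\le X$. We also remove the existence hypotheses from the density theorem, prove a partial converse, and prove the Judge–Zanello conjecture.

## 1. Introduction

Define $p_t(n)$ by $\sum_{n\ge0}p_t(n)q^n=\prod_{i\ge1}(1-q^i)^{-t}$, so that $p_1=p$. Let $N_t^{\rm odd}(X)$ and $N_t^{\rm even}(X)$ count the $n\le X$ for which $p_t(n)$ is odd and even, respectively. Let $\overline\delta_t$ and $\underline\delta_t$ be the upper and lower limits of $N_t^{\rm odd}(X)/X$, and write $\delta_t$ when they agree. It is conjectured that $\delta_t=1/2$ for every odd $t$ [JKZ]. For $t=1$ this is the Parkin–Shanks conjecture.

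### Previous results

*Conditional results.* The main theorem of [JKZ] assumes that the densities exist. It says that $\delta_t>0$ implies $\delta_1>0$ for $t=5,7,11,13,17,19,23,25$, and implies $\delta_3>0$ for $t=9,15,21,27$.

Judge and Zanello [JZ] conjectured an infinite family of identities behind these implications, indexed by $t$ and a modulus $a$. Chen [Ch] proved them when $a=3$ or $a$ is a power of a prime $\ge5$. Zanello [Z] deduced that $\delta_t>0$ implies $\delta_{\gcd(t,3)}>0$ for all odd $t$, provided $\delta_i$ exists for all odd $i\le t$ with $\gcd(i,3)=\gcd(t,3)$. The converse implication is raised as a problem in [JKZ], and the general identities are left open in [Z].

*Unconditional results.* Bellaïche, Green and Soundararajan [BGS] proved $N_t^{\rm odd}(X)\gg\sqrt X/\log\log X$. To my knowledge this is still the best bound for general $t$.

For $t=1$, Bellaïche and Nicolas [BN] proved $N_1^{\rm even}(X)\gg\sqrt X\log\log X$. Zheng, building on work of Ono and Swaminathan, proved $N_1^{\rm odd}(X)\gg\sqrt X$ (see [W]). The current record is due to Wang [W], from November 2026:
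$$\min\{N_1^{\rm odd}(X),N_1^{\rm even}(X)\}\gg \frac{X^{3/4}}{\log X\log\log X}.$$

### New results

**Theorem A.** *For every $t\ge1$, every $\varepsilon>0$ and all large $X$,*
$$\min\{N_t^{\rm odd}(X),N_t^{\rm even}(X)\}\gg_{t,\varepsilon}X^{11/14-\varepsilon}.$$

Here $11/14=0.7857\ldots$. The constant is ineffective, because we use Siegel's theorem.

**Theorem B.** *For $t=1$ and $t=3$,*
$$\limsup_{X\to\infty}\frac{\log N_t^{\rm odd}(X)}{\log X}\ \ge\ \frac{1+\sqrt5}{4}=0.8090\ldots$$

For odd $t$ we put, throughout the paper,
$$r=\gcd(t,3),\qquad s=t/r,\qquad u=3/r,\qquad w=8u=24/r.$$
Note that $\gcd(s,w)=1$.

**Theorem C.** *No density is assumed to exist in the following statements.*

1. *For odd $t$ we have $N_t^{\rm odd}(X)\le s^2N_r^{\rm odd}(sX)$. Hence $\overline\delta_t\le s^3\,\overline\delta_r$ and $\underline\delta_t\le s^3\,\underline\delta_r$.*
2. *Conversely, let $r\in\{1,3\}$. If $\overline\delta_r>0$, then $\overline\delta_t>0$ for infinitely many odd $t$ with $\gcd(t,3)=r$.*

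**Theorem D** ([JZ, Conjecture 2.4]). *Let $a,t$ be odd and positive, with $3\mid t$ if $3\mid a$. Define $b$ by $0\le b<a$ and $wb\equiv s\pmod a$, and let $k=\lceil t(a^2-1)/(24a)\rceil$. Then*
$$q^k\sum_{n\ge0}p_t(an+b)q^n\equiv\sum_{d\mid a}\sum_{j=0}^{\lfloor k/d\rfloor}\frac{\epsilon_{d,j}\,q^{dj}}{\prod_{i\ge1}(1-q^{di})^{at/d-24j}}\pmod 2$$
*for some $\epsilon_{d,j}\in\{0,1\}$, with $\epsilon_{1,0}=1$, and with $\epsilon_{d,j}=0$ whenever $at/d-24j<0$.*

Theorems A and B are the main results. We do not prove that any $\overline\delta_t$ is positive.

### Method

Modulo 2, the suitably normalized generating function of $p_t$ is a sum of Hecke translates of that of $p_r$. This gives Theorems C and D.

Wang [W] multiplies such a translate by a unary theta series. He obtains parity relations with about $X^{1/4}$ terms among values $p(n)$ with $n\le X$. We also use short relations, but construct shorter ones.

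We take the generating function of $p_{rK}$, for a large power of two $K=4R^2$, and multiply it by the theta series of a lattice $\mathbb Zv+R\mathbb Z^3$. The product is a sum of typically about $R$ Hecke translates. We can determine many of its coefficients at indices almost as large as $R^{8/3}$. This gives relations with about $X^{3/14}$ terms. Theorem B uses lattices of rank two instead. Similar rank two theta series occur in the work of Nicolas and Serre [NS].

## 2. Hecke operators modulo 2

Since $p_{2t}(2n)\equiv p_t(n)\pmod2$, it suffices to prove Theorem A for odd $t$. From now on $t$ is odd and fixed.

Series lie in $\mathbb F_2((q))$ unless they are called modular forms. We write $g[n]$ for the coefficient of $q^n$ in $g$, and set $g[n]=0$ for $n\notin\mathbb Z$. Put
$$H=q\prod_{i\ge1}(1-q^{wi})^r,\qquad c=H^{-1}=\sum_{n\ge0} p_r(n)q^{wn-1},\qquad f=H^{-s}=\sum_{n\ge0} p_t(n)q^{wn-s}.$$
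The discriminant form satisfies $\Delta\equiv q\prod_i(1-q^{8i})^3\equiv\sum_{n\ge0}q^{(2n+1)^2}\pmod 2$. Hence, modulo 2,
$$\Delta(q^u)=H^u.\tag{1}$$

For $a\ge1$ prime to $w$, define
$$(g|T_a)[n]=\sum_{d\mid\gcd(a,n)}g[an/d^2].$$
These are the usual Hecke operators reduced modulo 2, and they commute. Every unit modulo $w$ has square 1, so $T_a$ multiplies the residue classes of exponents modulo $w$ by $a$.

The following lemma is classical in substance. For $\sigma=-1$, $r=1$ and $a$ prime it appears in [W, §2].

**Lemma 1.** *For every $\sigma\in\mathbb Z$ we have $H^\sigma|T_a\in H^\sigma\,\mathbb F_2[H^{-1}]$.*

*Proof.* Let $\varphi=\eta^{24/u}$, where $\eta$ is Dedekind's function. It has weight $\kappa=12/u$ and a character $\chi$ of order $u$ on $SL_2(\mathbb Z)$. This character factors through $SL_2(\mathbb Z/u\mathbb Z)$ and has $\chi(-I)=1$. Let $J=E_4^{3/u}/\varphi$, so that $J^u$ is the $j$-invariant. Modulo 2 we have $\varphi(uz)\equiv H$ and $J(uz)\equiv H^{-1}$. Consider
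$$\Psi(z)=\sum_{\alpha d=a}\ \sum_{0\le b<d}d^{-\kappa\sigma}\,\varphi^\sigma\!\left(\frac{\alpha z+ub}{d}\right).$$

The matrices $A=\left(\begin{smallmatrix}\alpha&ub\\0&d\end{smallmatrix}\right)$ represent the integer matrices of determinant $a$ modulo left multiplication by $SL_2(\mathbb Z)$. Each is congruent modulo $u$ to $\pm D$, where $D=\operatorname{diag}(1,a)$. If $\gamma\in SL_2(\mathbb Z)$ and $A\gamma=\gamma'A'$, then $\gamma'\equiv\pm D\gamma D^{-1}\pmod u$. So $\chi(\gamma')$ does not depend on $A$.

Thus $\Psi$ has weight $\kappa\sigma$ and a character of order dividing $u$. That character is a power of $\chi$, since the abelianization of $SL_2(\mathbb Z)$ is cyclic. It follows that $\Psi/\varphi^\sigma$, multiplied by a suitable nonnegative power of $J$, is a polynomial in $J^u$. As $\Psi/\varphi^\sigma$ is holomorphic at the zeros of $J$, it is itself a polynomial in $J$.

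Write $\varphi^\sigma(uz)=\sum_n g_nq^n$. Then
$$\Psi(uz)=\sum_{\alpha d=a}d^{1-\kappa\sigma}\sum_n g_{dn}q^{\alpha n},$$
which is 2-integral and reduces to $H^\sigma|T_a$. Since $J(uz)\in q^{-1}+\mathbb Z[[q]]$, the polynomial has 2-integral coefficients. Reducing modulo 2 proves the lemma. ∎

**Lemma 2.** *If $F\in\mathbb F_2[H^{-1}]$ has all its exponents prime to $w$, then*
$$F=\sum_{a\ge1,\ F[-a]=1}c|T_a.$$

*Proof.* By definition $c|T_a=q^{-a}+O(q)$, and by Lemma 1 this is a polynomial in $H^{-1}$. The difference of the two sides is therefore a polynomial in $H^{-1}$ that is $O(q)$. So it is zero. ∎

In particular, let $S=\{a\ge1:f[-a]=1\}$. Then
$$f=\sum_{a\in S}c|T_a.\tag{2}$$
The largest element of $S$ is $s$.

## 3. Proofs of Theorems C and D

**Proof of Theorem C(1).** Suppose that $n\le X$ and $p_t(n)$ is odd. By (2) there are $a\in S$, $d\mid a$ and $n'\ge0$ such that $a(wn-s)/d^2=wn'-1$ and $p_r(n')$ is odd. Then $n'\le sX$, and $(a,d,n')$ determines $n$. There are at most $s^2$ pairs $(a,d)$. ∎

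**Proof of Theorem C(2).** Suppose that the support of $H^{-s}$ has density zero for all $s>s_0$ prime to $w$. We show that the support of $c$ has density zero.

For $k\neq0$ the series $H^k$ has no constant term, since it arises by repeated squaring from a series with only odd exponents. Let $\ell>3$ be prime. The coefficient of $H^{-s}$ in the polynomial $c|T_\ell=q^{-\ell}+O(q)$ is therefore the constant term of $H^s\cdot(c|T_\ell)$, which is $H^s[\ell]$.

The series $H,\dots,H^{s_0}$ are reductions of integral cusp forms on $\Gamma_0(9)$. After multiplying by powers of $E_4$, we may take these forms to have the same weight. By a theorem of Serre [S, §6], there is a set $\mathcal L$ of primes of positive density such that $T_\ell$, for $\ell\in\mathcal L$, annihilates modulo 2 all integral cusp forms of that weight and level. Thus $H^s[\ell]=0$ for $\ell\in\mathcal L$ and $1\le s\le s_0$.

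For $\ell\in\mathcal L$, the support of $c|T_\ell$ therefore has density zero. Hence so does the set of $n$ with $c[n]=1$ that are divisible by $\ell$ but not by $\ell^2$. For every finite $\mathcal L_0\subset\mathcal L$, the upper density of the support of $c$ is then at most
$$\prod_{\ell\in\mathcal L_0}(1-\ell^{-1}+\ell^{-2}).$$
This can be made arbitrarily small. ∎

**Proof of Theorem D.** The hypothesis says that $a$ is prime to $w$. Möbius inversion gives
$$\sum_nf[an]q^n=\sum_{d\mid a}\mu(d)\,(f|T_{a/d})(q^d).$$
The series $f|T_{a/d}$ begins with $q^{-sa/d}$, and its exponents are congruent to $-sa/d$ modulo $w$. By Lemma 1 it is a sum of powers $H^{-(sa/d-wj)}$ with $j\ge0$ and $sa/d-wj\ge s$. The term $j=0$ occurs.

Multiply the displayed identity by $q^{sa}$ and replace $q^w$ by $q$. The term indexed by $(d,j)$ becomes $q^{dj}\prod_i(1-q^{di})^{-(at/d-24j)}$. The left side becomes $q^{k'}\sum_np_t(an+b)q^n$, where
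$$k'=\frac{t(a^2-1)}{24a}+\frac ba.$$
Since $k'$ is an integer and $0\le b<a$, we have $k'=k$. Finally, every term that occurs has $at/d-24j\ge t>0$ and $dj\le t(a-d)/24\le k$. ∎

## 4. Short relations from theta series

Let $\vartheta=\sum_{n\in\mathbb Z}q^{n^2}$, so that $\vartheta\equiv1\pmod2$. The qualitative part of the next lemma is a special case of Serre's results on forms of prime power level [S]. We need the degree bound.

**Lemma 3.** *Let $N\ge4$ be a power of 2 and let $k\ge0$ be even. If $g\in M_k(\Gamma_0(N))$ has integer coefficients, then $g$ is congruent modulo 2 to a polynomial in $\Delta$ of degree at most $kN/8$.*

*Proof.* We first show, by induction on $N$ for all $k$ at once, that $g$ is a polynomial in $\Delta$ modulo 2.

Let $G=\sum_{n\text{ odd}}\sigma_1(n)q^n$. Then $G\equiv\Delta\pmod 2$. The space $M_k(\Gamma_0(4))$ has the integral triangular basis $\vartheta^{2k-4j}G^j=q^j+\cdots$, for $0\le j\le k/2$. This settles $N=4$.

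For $N\ge8$, the operator $U:\sum g_nq^n\mapsto\sum g_{2n}q^n$ maps forms on $\Gamma_0(N)$ to forms on $\Gamma_0(N/2)$. So $g|U$ and $(g\Delta)|U$ are polynomials in $\Delta$ modulo 2, and the second has no constant term. Separating even and odd exponents gives
$$g\equiv(g|U)^2+\Delta^{-1}\big((g\Delta)|U\big)^2\pmod2.$$
This completes the induction.

Now suppose that the polynomial has degree $d\ge1$. Consider the forms $g^i\Delta^j$ with $0\le i\le L$ and $0\le j<d$. Multiply each by a power of $\vartheta^4$ to bring its weight to $kL+12d$. Their reductions have distinct degrees $id+j$ in $\Delta$. So the forms are linearly independent over $\mathbb Q$, and hence over $\mathbb C$.

The index of $\Gamma_0(N)$ is $3N/2$, so the valence formula gives
$$(L+1)d\le \dim M_{kL+12d}(\Gamma_0(N))\le1+(kL+12d)N/8.$$
Letting $L\to\infty$ yields $d\le kN/8$. ∎

Let $R\ge4$ be a power of 2, and put
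$$K=4R^2.$$
Let $\nu\in\{2,3\}$. Call $v\in\mathbb Z^\nu$ *odd* if $|v|^2$ is odd. For odd $v$ put $\Lambda_v=\mathbb Zv+R\mathbb Z^\nu$, and let $\Omega_v$ be the set of odd vectors of $\Lambda_v$, taken up to sign.

An odd $x\in\Lambda_v$ satisfies $x\equiv kv\pmod R$ for some odd $k$. Hence $\Lambda_x=\Lambda_v$ and $|x|^2\equiv k^2|v|^2\pmod{2R}$. Since $k^2\equiv1\pmod{2R}$ forces $k\equiv\pm1\pmod R$, we have
$$x\in\Lambda_v,\quad |x|^2\equiv|v|^2\ (\mathrm{mod}\ K)\quad\Longrightarrow\quad x\equiv\pm v\ (\mathrm{mod}\ R).\tag{3}$$

Define
$$\theta_v=\sum_{x\in\Omega_v}q^{|x|^2},\qquad F_v=\theta_v(q^u)\,H^{-K},\qquad e(x)=K-u|x|^2.$$
Because $K$ is a power of 2, we have $H^{-K}=c(q^K)$. Therefore
$$F_v[n]=\sum_{x\in\Omega_v}c\!\left[\frac{n-u|x|^2}{K}\right].\tag{4}$$

**Proposition 4.** *For every odd $v$,*
$$F_v=\sum_{x\in\Omega_v,\ e(x)>0}c|T_{e(x)}.\tag{5}$$
*Consequently, for every prime $m>\max(K,s)$,*
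$$\sum_{x\in\Omega_v,\ e(x)>0}f[m\,e(x)]=\sum_{a\in S}\ \sum_{x\in\Omega_v}c\!\left[\frac{am-u|x|^2}{K}\right]\quad\text{in }\mathbb F_2.\tag{6}$$

*Proof.* Let $L$ be a lattice with $R\mathbb Z^4\subseteq L\subseteq\mathbb Z^4$. Its Gram determinant is a square, and its dual lies in $R^{-1}\mathbb Z^4$. By the classical theorem of Hecke and Schoeneberg on theta series, $\sum_{x\in L}q^{|x|^2}$ lies in $M_2(\Gamma_0(4R^2))$, with trivial character.

Apply this to $\Lambda_v\oplus\mathbb Z^{4-\nu}$ and to $(2\mathbb Zv+R\mathbb Z^\nu)\oplus\mathbb Z^{4-\nu}$. Half the difference of the two theta series is $\theta_v\vartheta^{4-\nu}$, with $\theta_v$ viewed over $\mathbb Z$. By Lemma 3, $\theta_v$ is modulo 2 a polynomial in $\Delta$ of degree at most $R^2$.

By (1), $\theta_v(q^u)$ is then a polynomial in $H$ of degree at most $3R^2<K$. So $F_v\in\mathbb F_2[H^{-1}]$.

The exponents of $F_v$ have the form $u|x|^2+Ki$, with $i\ge-1$ and $i\equiv-1\pmod w$. They are prime to $w$. Only $i=-1$ can give a negative exponent, so the principal part of $F_v$ is $\sum_{e(x)>0}q^{-e(x)}$. Lemma 2 now gives (5).

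Apply $\sum_{a\in S}T_a$ to (5). By (2) and commutativity,
$$\sum_{a\in S}F_v|T_a=\sum_{x\in\Omega_v,\ e(x)>0}f|T_{e(x)}.$$
The prime $m$ divides no $a\in S$ and no positive $e(x)$. Comparing coefficients of $q^m$ and using (4) gives (6). ∎

## 5. Proof of Theorem A

### 5.1. Counting tools

We use two standard facts.

**(G)** If $n\equiv1\pmod8$, there are $\gg_\varepsilon n^{1/2-\varepsilon}$ primitive vectors $v\in\mathbb Z^3$ with $|v|^2=n$. This follows from Gauss's three squares formula and Siegel's class number bound.

**(D)** Fix positive integers $a,s$. Uniformly in $h\ne0$, the equation $sy^2-az^2=h$ has $\ll_{a,s,\varepsilon}Z^\varepsilon$ integer solutions with $|y|,|z|\le Z$. To see this, write it as $(sy)^2-asz^2=sh$. If $as$ is a square, use the divisor bound. Otherwise use the divisor bound for ideals of $\mathbb Q(\sqrt{as})$, and note that each ideal has $O(\log 2Z)$ generators in the given range.

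We also need a form of the estimate behind Linnik's "basic lemma", which goes back to Gauss and Venkov; see [ELMV] for a modern treatment. We include a proof.

**Lemma 5.** *Let $n,n',B$ be integers with $n$ positive and odd and $D=nn'-B^2>0$. Let $h^2$ be the largest square dividing $n$. The number of pairs $v,x\in\mathbb Z^3$ with $v$ primitive and*
$$|v|^2=n,\qquad |x|^2=n',\qquad v\cdot x=B$$
*is $\ll_\varepsilon h\,(nn')^\varepsilon$.*

*Proof.* Extend $v$ to a basis $v,y$ of $\mathbb Z^3\cap(\mathbb Qv+\mathbb Qx)$. Choose $y$ so that $x=jv+gy$ with $g\ge1$, and so that $B'=v\cdot y$ lies in $[0,n)$.

The Gram matrix $Q$ of $v,y$ has determinant $D'=D/g^2$, and $B'^2\equiv-D'\pmod n$. For each $g$, this congruence has $\ll hn^\varepsilon$ solutions, since it has at most $2p^{\lfloor k/2\rfloor}$ solutions modulo an odd prime power $p^k$. So there are $\ll h(nn')^\varepsilon$ pairs $(g,B')$. Each pair determines $Q$ and $j$.

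Fix one such pair, and extend $v,y$ to a basis $v,y,z$ of $\mathbb Z^3$. The Gram matrix of this basis is $\left(\begin{smallmatrix}Q&b\\ b^{T}&l\end{smallmatrix}\right)$, with $b\in\mathbb Z^2$, and it has determinant 1. Thus
$$l-b^TQ^{-1}b=1/D'.$$
It follows that $b$ has order $D'$ in the group $\mathbb Z^2/Q\mathbb Z^2$, so it generates that group. Any other possible class is therefore $\lambda b$ with $\lambda^2\equiv1\pmod{D'}$. This leaves $\ll D^\varepsilon$ classes.

Changing $z$ by an element of $\mathbb Zv+\mathbb Zy$ moves $b$ to a fixed representative of its class, and then $l$ is determined. A Gram matrix determines a basis of $\mathbb Z^3$ up to the 48 isometries of $\mathbb Z^3$. The lemma follows on renaming $\varepsilon$. ∎

### 5.2. Sources

Fix $0<\rho<1/2$ and put $\varepsilon=\rho/10$. Implied constants may depend on $t$ and $\rho$. Take $\nu=3$, let $R$ be a large power of 2, and put
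$$Y=R^{2/3-\rho},\qquad M=R^2Y.$$

Let $\mathcal P$ be the set of primes $m\in(M,2M]$ with $sm\equiv u-K\pmod w$. Since $u-K$ is prime to $w$, we have $|\mathcal P|\gg M/\log M$. For $m\in\mathcal P$, the number
$$n_m=(sm+K)/u$$
is an integer, congruent to 1 modulo 8 and of size $\asymp M$.

Form $\mathcal P'$ by removing from $\mathcal P$:

- the least element of each residue class modulo $K$;
- every $m$ for which $h^2\mid n_m$ for some $h>(\log M)^2$.

This removes $O(K+M/(\log M)^2)$ primes, so $|\mathcal P'|\gg M/\log M$.

For $m\in\mathcal P'$, let $m^-$ be the largest element of $\mathcal P$ with $m^-<m$ and $m^-\equiv m\pmod K$. The map $m\mapsto m^-$ is injective.

A *source* is a primitive $v\in\mathbb Z^3$ with $|v|^2=n_m$ for some $m\in\mathcal P'$. By (G), there are $\gg M^{3/2-\varepsilon}$ sources.

Call a source $v$ *isolated* if the only pairs $(a,x)\in S\times\Lambda_v$ satisfying
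$$|x|\le|v|,\qquad s|x|^2\equiv a|v|^2\pmod K\tag{7}$$
are $(s,\pm v)$.

**Lemma 6.** *Let $v$ be an isolated source with $|v|^2=n_m$. Then there is $x\in\Omega_v$ with $e(x)>0$ and*
$$f[m\,e(x)]\ne f[m^-e(x)].$$

*Proof.* Let $m'\in\{m,m^-\}$, and consider the right side of (6) at the prime $m'$. A nonzero term indexed by $(a,x)$ requires
$$u|x|^2\equiv am\pmod K\qquad\text{and}\qquad u|x|^2\le am'+K\le sm+K=u|v|^2.$$
Since $u|v|^2\equiv sm\pmod K$ and $u$ is odd, these conditions imply (7). So only $a=s$, $x=\pm v$ can contribute, and the right side of (6) equals
$$c\!\left[-1-\frac{s(m-m')}{K}\right].$$
This is 1 for $m'=m$ and 0 for $m'=m^-$. The two left sides of (6) therefore differ. They are sums over the same set of vectors $x$, so they differ in some term. ∎

### 5.3. Almost all sources are isolated

**Lemma 7.** *The number of sources that are not isolated is $\ll M^{3/2+\varepsilon}R^{-3\rho/2}$.*

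*Proof.* Suppose that $(a,x)\ne(s,\pm v)$ satisfies (7). Write $x\equiv kv\pmod R$. Then $sk^2\equiv a\pmod R$. As $a$ and $s$ are odd, this leaves at most four classes $k$ modulo $R$. So we may fix $a$ and $k$.

All coordinates of $v$ and $x$ are $O(\sqrt M)$, and $\sqrt M\ge R$. Put $\phi_j=sx_j^2-av_j^2$. Then
$$\phi_1+\phi_2+\phi_3\equiv0\pmod K.$$

*Case 1: some $\phi_j$ is nonzero, say $\phi_3$.* Since $x_j\equiv kv_j\pmod R$, each of the pairs $(v_1,x_1)$ and $(v_2,x_2)$ can be chosen in $O(M/R)$ ways. These choices fix $\phi_3$ modulo $K$. As $\phi_3=O(M)$, it has $O(Y)$ possible values. By (D), each nonzero value gives $O(M^\varepsilon)$ pairs $(v_3,x_3)$. The total is
$$\ll\frac{M^{2+\varepsilon}Y}{R^2}=\frac{M^{3/2+\varepsilon}Y^{3/2}}{R}=M^{3/2+\varepsilon}R^{-3\rho/2}.$$

*Case 2: all $\phi_j$ vanish.* Since $v$ is primitive, $s$ divides $a$. Hence $a=s$, and $x_j=\pm v_j$ for each $j$. By (3), after replacing $x$ by $-x$ if necessary, we have $x\equiv v\pmod R$. As $x\ne v$, some $j$ has $x_j=-v_j$, and so $R\mid2v_j$. There are $O(M^{3/2}/R)$ such vectors $v$, which is within the stated bound. ∎

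Since $M\le R^3$, we have $M^{2\varepsilon}\le R^{3\rho/5}$. The bound in Lemma 7 is therefore $o(M^{3/2-\varepsilon})$, and
$$\#\{\text{isolated sources}\}\gg M^{3/2-\varepsilon}.\tag{8}$$

### 5.4. Each coefficient is used by few sources

**Lemma 8.** *Fix $m\in\mathcal P'$ and an integer $e$ with $0<e<K$. There are $\ll M^\varepsilon\sqrt Y$ sources $v$ with $|v|^2=n_m$ for which some $x\in\Omega_v$ has $e(x)=e$.*

*Proof.* The norm $n'=|x|^2=(K-e)/u$ is fixed, odd and less than $K$. Put $B=v\cdot x$. Since $x$ is a multiple of $v$ modulo $R$, the cross product $v\times x$ is divisible by $R$. Hence
$$n_mn'-B^2=|v\times x|^2\equiv0\pmod{R^2}.$$
As $n_mn'$ is odd, $B$ lies in at most four classes modulo $R^2$. Also $|B|\le\sqrt{n_mK}\ll R^2\sqrt Y$. So there are $O(\sqrt Y)$ possible values of $B$.

The vector $v$ is primitive and $0<|x|<|v|$, so $v\times x\ne0$. Lemma 5 therefore applies, with $h\le(\log M)^2$. It gives $O(M^\varepsilon)$ pairs $(v,x)$ for each $B$. ∎

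### 5.5. Conclusion

Let $\mathcal E$ be the set of pairs $(m,e)$ with $m\in\mathcal P'$, $0<e<K$ and $f[me]\ne f[m^-e]$. By Lemma 6, (8) and Lemma 8,
$$|\mathcal E|\gg\frac{M^{3/2-2\varepsilon}}{\sqrt Y}=RM^{1-2\varepsilon}\ge R^{11/3-2\rho}.$$

Let $(m,e)\in\mathcal E$. One of $me$ and $m^-e$ lies in the support of $f$, and $m\equiv m^-\pmod w$. So both are congruent to $-s$ modulo $w$. Thus one of
$$p_t\!\left(\frac{me+s}{w}\right),\qquad p_t\!\left(\frac{m^-e+s}{w}\right)$$
is odd and the other is even. Both arguments are at most $MK\le4R^{14/3}$.

A product $m'e$ with $m'\in\mathcal P$ and $0<e<K$ determines $m'$, as its only prime factor exceeding $K$. Since $m\mapsto m^-$ is injective, each argument arises from at most two elements of $\mathcal E$. Therefore
$$\min\{N_t^{\rm odd}(4R^{14/3}),\,N_t^{\rm even}(4R^{14/3})\}\ge|\mathcal E|/2\gg R^{11/3-2\rho}.$$

Given large $X$, let $R$ be the largest power of 2 with $4R^{14/3}\le X$. We obtain the lower bound $X^{11/14-3\rho/7}$. Since $\rho$ can be arbitrarily small, Theorem A follows. ∎

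## 6. Proof of Theorem B

Here $t=r$ and $f=c$. The proof of Theorem A used only the polar coefficient $c[-1]$ in (4). We now use the other nonzero coefficients of $c$, which makes a lower bound at one scale produce a lower bound at a larger scale.

Put
$$C(X)=\#\{n\le X:c[n]=1\},\qquad\beta=\limsup_{X\to\infty}\frac{\log C(X)}{\log X}.$$
Then $\beta$ is the quantity in Theorem B, and $\beta>1/2$ by Theorem A.

Fix a small $\varepsilon>0$. We have $C(X)\ll X^{\beta+\varepsilon}$ for all $X\ge1$. There are also arbitrarily large $Y$ with $C(Y)\ge Y^{\beta-\varepsilon}$. Take such a $Y$, and choose a power of two $R\asymp Y^{\beta+2\varepsilon}$. We apply Section 4 with $\nu=2$.

**Step 1: many coefficients $F_v[m]$ equal 1.** Consider the pairs $(i,v)$ with
$$1\le i\le Y,\qquad c[i]=1,\qquad v\in\mathbb Z^2\text{ odd},\qquad u|v|^2\le KY.$$
There are $\gg C(Y)R^2Y$ of them. To each pair attach the integer $m=Ki+u|v|^2\le2KY$, which need not be prime.

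Call $(i,v)$ *spoiled* if the sum (4) for $F_v[m]$ has a nonzero term with $x\neq\pm v$. In that case $m=Ki'+u|x|^2$ for some $i'\le2Y$ with $c[i']=1$.

By (3), after changing the sign of $x$ if necessary, we have $x=v+Rz$ with $z\in\mathbb Z^2$ and $0<|z|\ll\sqrt Y$. Moreover,
$$2R\,v\cdot z+R^2|z|^2=K(i-i')/u.$$

For fixed $i,i',z$, this confines $v$ to a line perpendicular to $z$. Integer points on that line are spaced $|z|/g(z)$ apart, where $g(z)$ is the greatest common divisor of the coordinates of $z$. Since $|v|\ll R\sqrt Y$ and $|z|\ll\sqrt Y$, there are $\ll R\sqrt Y\,g(z)/|z|$ choices of $v$. For $Z\ge2$,
$$\sum_{0<|z|\le Z}\frac{g(z)}{|z|}\le\sum_{g\le Z}\ \sum_{0<|z'|\le Z/g}\frac1{|z'|}\ll Z\log Z.$$
So the number of spoiled pairs is $\ll C(Y)\,C(2Y)\,RY\log Y$. By the choice of $R$, this is $o(C(Y)R^2Y)$.

An unspoiled pair has $F_v[m]=1$, and it is determined by $(\Lambda_v,m)$ up to the sign of $v$. Let $W$ be the number of distinct pairs $(\Lambda_v,m)$ with $1\le m\le2KY$ and $F_v[m]=1$. We have shown that
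$$W\gg C(Y)R^2Y\gg Y^{1+3\beta}.\tag{9}$$

**Step 2: an upper bound for $W$.** Put $X=2K^2Y\asymp Y^{1+4\beta+8\varepsilon}$. If $F_v[m]=1$, then (5) gives a vector $x\in\Omega_v$ with $e=e(x)>0$, and a divisor $d$ of $\gcd(e,m)$, such that
$$c[n]=1,\qquad\text{where }\ 1\le n=em/d^2\le X/d^2.$$

Given $d$ and $n$, the divisor bound leaves $O(X^\varepsilon)$ pairs $(e,m)$. Given $e$, there are $O(X^\varepsilon)$ vectors $x\in\mathbb Z^2$ with $e(x)=e$. Finally, $x$ determines the lattice, since $\Lambda_v=\Lambda_x$. As $\beta>1/2$, we get
$$W\ll X^{2\varepsilon}\sum_{d\le\sqrt X}C(X/d^2)\ll X^{\beta+3\varepsilon}.\tag{10}$$

Compare (9) and (10), let $Y\to\infty$, and then let $\varepsilon\to0$. This gives $1+3\beta\le\beta(1+4\beta)$, that is, $4\beta^2-2\beta-1\ge0$. Since $\beta>0$, we conclude that $\beta\ge(1+\sqrt5)/4$. ∎
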